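\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{enumerate,hyperref,mathtools,amssymb,amsfonts}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\Lip}{\operatorname{Lip}_0}
\newcommand{\Span}{\operatorname{span}}
\newcommand{\Id}{\operatorname{Id}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\Ed}{\mathcal{E}}
\newcommand{\ep}{\varepsilon}
\newcommand{\compl}{\stackrel{c}{\hookrightarrow}}

\begin{document}
\title[On finite-dimensional summands of Lipschitz-free spaces]{On finite-dimensional summands of Lipschitz-free spaces and applications}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Lipschitz-free space $\mathcal{F}(X)$ over an infinite-dimensional Banach space $X$ of density $\kappa$ contains an almost isometric, almost $1$-complemented copy of every $\ell_1$-sum of $\kappa$ finite-dimensional spaces. This strengthens the $\ell_1$-sum theorem of Candido and Guzm\'an, and it extends their classification from $\mathcal{L}_p$-spaces to all infinite-dimensional Banach spaces: $\mathrm{Lip}_0(X)$ and $\mathrm{Lip}_0(Y)$ are isomorphic if and only if $X$ and $Y$ have the same density. Further, we show that the $\ell_1$-sum theorem fails for general metric spaces. More precisely, there is a countable compact metric space whose Lipschitz-free space is not even isomorphic to its square.
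\end{abstract}

\maketitle

\section{Introduction}
This paper studies how much of a Banach space $X$ can be recovered from the isomorphic type of its Lipschitz-free space $\F(X)$, or of the dual space $\Lip(X)$. The free space retains a good deal. For instance, $\F(\ell_p)$ is not isomorphic to $\F(c_0)$ when $1<p<\infty$ \cite{ANPP}, and C\'uth and Kalenda \cite{CutKal} recently showed that $\F(\ell_2)$ determines $\ell_2$ among the infinite-dimensional Banach spaces. Nothing of this kind is known for the duals. Candido and Guzm\'an \cite[\S 1]{CanGuz} pointed out that no one had found two infinite-dimensional Banach spaces of equal density with non-isomorphic spaces of Lipschitz functions. We will see that no such pair exists.

The known isomorphism theorems rest on infinite sums. Kaufmann \cite{Kauf} proved that $\F(X)$ is always isomorphic to its countable $\ell_1$-sum. For $X$ of density $\kappa$, H\'ajek and Novotn\'y \cite{HajNov} found a complemented copy of $\ell_1(\kappa)$ in $\F(X)$, and Candido and Guzm\'an \cite[Theorem 1]{CanGuz} obtained
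\begin{equation}\label{CG}
\F(X)\sim \left(\bigoplus_{\kappa}\F(X)\right)_{\ell_1}.
\end{equation}
Extending \cite{CCD} and \cite{CanKau}, they deduced that for an $\mathcal{L}_p$-space $X$ the space $\Lip(X)$ depends only on $p$ and $\kappa$ \cite[Theorem 3]{CanGuz}.

Our work has three parts. In the first we show that an arbitrary finite-dimensional space can be added to each summand in \eqref{CG}.

\begin{theorem}\label{MainSum}
Let $X$ be an infinite-dimensional Banach space of density $\kappa$ and let $(E_\alpha)_{\alpha<\kappa}$ be finite-dimensional Banach spaces. For every $\ep>0$, the space $\left(\bigoplus_{\alpha<\kappa}E_\alpha\right)_{\ell_1}$ is $(1+\ep)$-isomorphic to a $(1+\ep)$-complemented subspace of $\F(X)$. Moreover,
\[\F(X)\sim \left(\bigoplus_{\alpha<\kappa}\bigl(\F(X)\oplus_1E_\alpha\bigr)\right)_{\ell_1}.\]
\end{theorem}

In particular $\F(X)$ has no finite cotype, even for $X=\ell_2$. For $X=\ell_1$ this consequence is due to Bourgain \cite{Bour}.

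In the second part we pass to the duals. It turns out that neither the value of $p$ nor the $\mathcal{L}_p$-structure matters in the classification of \cite{CanGuz}.

\begin{theorem}\label{Classification}
Let $X$ and $Y$ be infinite-dimensional Banach spaces. Then $\Lip(X)\sim\Lip(Y)$ if and only if $X$ and $Y$ have the same density.
\end{theorem}

The common isomorphic type is an $\ell_\infty$-sum of finite-dimensional spaces. In the separable case it is the universal conjugate space of Johnson \cite{Johnson}. The proof also applies to convex sets and to nets, see Theorem \ref{Model}, and so it answers \cite[Question 3]{CCD}.

\begin{corollary}\label{Nets}
If $\mathcal{N}$ is a net in a Banach space $X$, then $\Lip(\mathcal{N})\sim\Lip(X)$.
\end{corollary}

For finite-dimensional $X$ this was proved in \cite{CCD}. Aliaga and Medina \cite{AliMed} showed that $\Lip(\mathcal{N})$ always contains a complemented copy of $\Lip(X)$, and noted that the isomorphism was not known for any infinite-dimensional $X$. The next corollary settles, in particular, whether $\Lip(\ell_2)$ has the approximation property, a problem discussed in \cite{HajRus}.

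\begin{corollary}\label{Universal}
Let $X$ be an infinite-dimensional Banach space of density $\kappa$. Then $\Lip(X)$ contains a complemented copy of $Y^*$ for every Banach space $Y$ of density at most $\kappa$. Consequently, $\Lip(X)$ fails the approximation property.
\end{corollary}

The third part concerns the scope of \eqref{CG}. Aliaga and Medina \cite[Question 2]{AliMed} asked whether the free space over every infinite metric space is isomorphic to its countable $\ell_1$-sum. The survey \cite[\S 2]{Aliaga} lists this as open, together with its versions for squares and for Lipschitz spaces. One example answers all of them.

\begin{theorem}\label{Square}
There is a countably infinite compact metric space $M$ such that $\Lip(M)$ has no complemented subspace isomorphic to $\Lip(M)\oplus\Lip(M)$. Hence $\F(M)$ is isomorphic neither to its square nor to its countable $\ell_1$-sum.
\end{theorem}

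Section \ref{Sec-Term} fixes the notation, and Section \ref{Sec-Aux} contains three elementary propositions. Theorem \ref{MainSum} is proved in Section \ref{Sec-ell1}, Theorem \ref{Classification} and the corollaries in Section \ref{Sec-ellinfty}, and Theorem \ref{Square} in Section \ref{Sec-Square}.

\section{Terminology and Preliminaries}
\label{Sec-Term}
All Banach spaces are real, and $\kappa$ is an infinite cardinal. We write $L(f)$ for the Lipschitz number of a map $f$ and $B[a,r]$ for a closed ball. The distortion of an injective map $u$ between metric spaces is $L(u)L(u^{-1})$. A net is a subset which is $c$-dense and $c'$-separated for some $c,c'>0$.

For a pointed metric space $M$, the space $\Lip(M)$ consists of the Lipschitz functions $f:M\to\R$ with $f(0)=0$, normed by $L(f)$. The evaluations $\delta_x$ generate its predual $\F(M)$. For $S\subset M$ we identify $\F(S)$ isometrically with $\overline{\Span}\{\delta_x-\delta_y:x,y\in S\}$. A Lipschitz map $F$ from $M$ to a Banach space $E$ induces an operator $\widehat F:\F(M)\to E$ of norm $L(F)$ with
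\[\widehat F(\delta_x-\delta_y)=F(x)-F(y).\]
Likewise, a Lipschitz map $u:M\to M'$ induces $u_*:\F(M)\to\F(M')$ of norm $L(u)$. These facts and McShane's extension theorem can be found in \cite{Weaver}.

The symbol $X\sim Y$ means that $X$ and $Y$ are isomorphic. We say that $Y\compl X$ with constant $\lambda$ if there are operators $U:Y\to X$ and $P:X\to Y$ with $PU=\Id_Y$ and $\|P\|\|U\|\leq\lambda$. Then $Y$ is $\lambda$-isomorphic to a $\lambda$-complemented subspace of $X$. For Dvoretzky's theorem, the principle of local reflexivity and Pe{\l}czy\'nski's decomposition method we refer to \cite{AlbKal}.

Besides \eqref{CG}, we use the following case of \cite[Theorem 2]{CanGuz}. Let $\varGamma$ be the family of all finite subsets, containing $0$, of an infinite dense subset of $M$ which contains $0$. Then
\begin{equation}\label{Ultra}
\Lip(M)\compl\left(\bigoplus_{S\in\varGamma}\Lip(S)\right)_{\ell_\infty}.
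\end{equation}

We call a metric space $M$ \emph{$(\kappa,D)$-rich} if, for every family $(S_\alpha)_{\alpha<\kappa}$ of finite subsets of $\ell_2$ and every $\theta\geq1$, there are balls $B[a_\alpha,r_\alpha]$ in $M$, with $r_\alpha>0$, such that $S_\alpha$ embeds into $B[a_\alpha,r_\alpha]$ with distortion at most $D$ and
\begin{equation}\label{Separated}
d(a_\alpha,a_\beta)\geq\theta(r_\alpha+r_\beta)\qquad(\alpha\neq\beta).
\end{equation}
A metric space containing a bi-Lipschitz copy of a $(\kappa,D)$-rich space is clearly $(\kappa,D')$-rich for some $D'$.

A finite connected graph $G=(V,\Ed)$ carries its shortest path metric. After orienting the edges, we represent a step from $x$ to a neighbor $y$ by a signed unit vector $[x,y]=-[y,x]$ of $\ell_1(\Ed)$, and we put $[x,x]=0$. A walk is identified with the sum of its steps. The operator $\partial:\ell_1(\Ed)\to\F(G)$ given by $\partial[x,y]=\delta_y-\delta_x$ maps the closed unit ball onto the closed unit ball. Its kernel has dimension $|\Ed|-|V|+1$. Every $z\in\ker\partial$ is a positive combination of directed cycles in which no cancellation occurs. Therefore
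\begin{equation}\label{Girth}
|z(e)|\leq\|z\|_1/g\quad\text{if the edge $e$ lies on no cycle of length less than $g$.}
\end{equation}

\section{Auxiliary Results}
\label{Sec-Aux}
The first two propositions reduce Theorem \ref{MainSum} to a statement about one finite-dimensional space. The third is needed only for Theorem \ref{Square}.

\begin{proposition}\label{Rich}
Let $M$ be an infinite-dimensional convex subset of a Banach space $X$, or a net in an infinite-dimensional Banach space $X$. If $M$ has density $\kappa$, then $M$ is $(\kappa,D)$-rich for every $D>1$.
\end{proposition}
\begin{proof}
Fix $(S_\alpha)_{\alpha<\kappa}$ and $\theta$, and suppose first that $M$ is convex. Let $A_n$ be a maximal $1/n$-separated subset of the ball of radius $n$ about a fixed point of $M$. Then $\bigcup_nA_n$ is dense in $M$. Take a sequence of disjoint open balls of $M$ and place a homothetic copy of $A_n$ in the $n$-th one. The union of these copies is discrete and has at least $\kappa$ points. Hence there are $a_\alpha\in M$ and $r_\alpha>0$ satisfying \eqref{Separated}.

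By Dvoretzky's theorem, $\Span(M-a_\alpha)$ contains a copy of $S_\alpha$ of distortion at most $D$. This copy lies in the span of linearly independent vectors $x_1,\ldots,x_k\in M-a_\alpha$. The simplex with vertices $0,x_1,\ldots,x_k$ lies in $M-a_\alpha$ and has relative interior points arbitrarily near $0$. So the copy can be shrunk and translated into $M\cap B[a_\alpha,r_\alpha]$.

Now let $M$ be a $c$-dense net. Then $X$ has density $\kappa$, and Riesz's lemma gives unit vectors $(x_\alpha)_{\alpha<\kappa}$ at mutual distances at least $1/2$. For $s\geq t>0$ and $\alpha\neq\beta$, the number $\|sx_\alpha-tx_\beta\|$ is at least $s-t$ and at least $s/2-(s-t)$. It is therefore at least $s/4\geq(s+t)/8$.

Choose a copy $S'_\alpha\subset X$ of $S_\alpha$ of distortion less than $D$. Dilate it so much that the distortion stays below $D$ when its points are moved by at most $c$. Put
\[r_\alpha=2c+\max_{x\in S'_\alpha}\|x\|,\qquad b_\alpha=8(\theta+1)r_\alpha x_\alpha.\]
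It remains to replace $b_\alpha$ by a point $a_\alpha\in M$, and the points of $b_\alpha+S'_\alpha$ by points of $M$, each within distance $c$.
\end{proof}

\begin{proposition}\label{Gluing}
Let $\eta>0$ and let $B[a_\alpha,r_\alpha]$, $\alpha<\kappa$, be balls in a metric space $M$ satisfying \eqref{Separated} with $\theta=2e^{1/\eta}$. Suppose that there are Banach spaces $E_\alpha$, operators $U_\alpha:E_\alpha\to\F(B[a_\alpha,r_\alpha])$ and Lipschitz maps $F_\alpha:M\to E_\alpha$ with $\widehat F_\alpha U_\alpha=\Id_{E_\alpha}$ and $\|U_\alpha\|L(F_\alpha)\leq\lambda$. Then $\left(\bigoplus_{\alpha<\kappa}E_\alpha\right)_{\ell_1}\compl\F(M)$ with constant $(1+\eta)\lambda$.
\end{proposition}
\begin{proof}
We may assume that $\|U_\alpha\|\leq1$, $L(F_\alpha)\leq\lambda$ and $F_\alpha(a_\alpha)=0$. Put $R_\alpha=e^{1/\eta}r_\alpha$. Let $\varphi_\alpha(t)$ equal $1$ for $t\leq r_\alpha$, $\eta\log(R_\alpha/t)$ for $r_\alpha\leq t\leq R_\alpha$, and $0$ for $t\geq R_\alpha$. Define $G_\alpha(x)=\varphi_\alpha(d(x,a_\alpha))F_\alpha(x)$. If $s=d(x,a_\alpha)\leq t=d(y,a_\alpha)$, then $s|\varphi_\alpha(s)-\varphi_\alpha(t)|\leq\eta(t-s)$, so
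\[\|G_\alpha(x)-G_\alpha(y)\|\leq\lambda d(x,y)+\lambda s|\varphi_\alpha(s)-\varphi_\alpha(t)|\leq(1+\eta)\lambda d(x,y).\]
The map $G_\alpha$ is bounded by $\lambda R_\alpha$ and vanishes outside $B[a_\alpha,R_\alpha]$. For $\alpha\neq\beta$ these balls are at distance at least $R_\alpha+R_\beta$. Hence $G=(G_\alpha)_{\alpha<\kappa}$ is a $(1+\eta)\lambda$-Lipschitz map into the $\ell_1$-sum. The operator $U((x_\alpha)_\alpha)=\sum_\alpha U_\alpha x_\alpha$ has norm at most $1$. On $B[a_\alpha,r_\alpha]$ we have $G_\alpha=F_\alpha$ and $G_\beta=0$ for $\beta\neq\alpha$, so $\widehat GU$ is the identity.
\end{proof}

For a set $S$ of vertices of a graph, let $S^+$ consist of $S$ and its neighbors.

\begin{proposition}\label{RandomGraph}
Let $g\geq2$ be an integer and let $0<\tau\leq1/2$. For every sufficiently large integer $b$ there is a graph $(V,\Ed)$ with $N=b^{2g}$ vertices such that:
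\begin{enumerate}[\upshape(i)]
\item $|\Ed|\geq2N$, and at most $N/8$ edges lie on cycles of length less than $g$;
\item $|S^+|>\min\{b|S|,(1-\tau)N\}$ for every nonempty $S\subset V$;
\item for every integer $q\geq1$, each $S\subset V$ with $|S|\leq N/b^{5q}$ spans at most $(1+1/q)|S|$ edges.
\end{enumerate}
\end{proposition}
\begin{proof}
Join each pair of vertices independently with probability $p=b^2/N$. We check that each property holds with probability tending to $1$ as $b\to\infty$.

The number of edges is binomial with mean $b^2(N-1)/2$. The expected number of edges on cycles of length less than $g$ is at most $\sum_{l<g}(Np)^l\leq gN/b^2$. So (i) follows from the inequalities of Chebyshev and Markov.

If (ii) fails for a set $S$ of size $s$, there is $S'\supset S$ with $|S'|\leq bs$, $|V\setminus S'|\geq\tau N$ and no edge between $S$ and $V\setminus S'$. The probability that such a pair exists is at most $\sum_{s\geq1}(N^{b+1}e^{-\tau b^2})^s$, which tends to $0$.

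In (iii) only $q\leq g$ matters. Let $s\geq1$ satisfy $u=N/s\geq b^{5q}$, and put $m=\lceil(1+1/q)s\rceil$. Some set of size $s$ spans at least $m$ edges with probability at most
\[\binom Ns\binom{s^2}mp^m\leq(eu)^s\left(\frac{eb^2}u\right)^{(1+1/q)s}\leq\left(e^3b^4u^{-1/q}\right)^s\leq\left(\frac{e^3}b\right)^s.\]
The sum of these bounds over $s\geq1$ and $q\leq g$ tends to $0$.
\end{proof}

\section{On large $\ell_1$-sums of finite-dimensional spaces}
\label{Sec-ell1}

We will copy a finite-dimensional space $E$ into a free space by means of a staircase with steps at many scales. Each jump of the staircase is labeled by a vertex of the unit ball of $E$, and a Lipschitz map into $E$ reads off the labels. Summed over the scales, the jumps satisfy the linear relations between the vertices, up to an error which does not depend on the number of scales. Averaging then removes the error. The steps at one scale resemble the multigrids of de Bruijn \cite{Bruijn}, and integration by parts is used in the spirit of the lifting theorem of Godefroy and Kalton \cite{GodKal}.

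Let $E$ be a space whose unit ball is the convex hull of vectors $q_1,\ldots,q_N$, where $N=2m\geq4$ and $q_{j+m}=-q_j$ for $j\leq m$. Repetitions are allowed. Define $Q:\ell_1^N\to E$ by $Qe_j=q_j$, and put
\[K=\Bigl\{y\in\R^N:\ \sum_{j=1}^Ny_j=0,\ Qy=0\Bigr\}.\]
No coordinate vanishes identically on $K$, because $e_j+e_{j+m}-e_l-e_{l+m}\in K$ for $j,l\leq m$. We extend the vectors $q_i$ and the coordinates $y_i$ to all $i\in\N$ with period $N$. Sums over a full period vanish, so for $y\in K$ and every finite interval $I\subset\N$,
\begin{equation}\label{Partial}
\Bigl|\sum_{i\in I}y_i\Bigr|\leq\|y\|_1\quad\text{and}\quad\Bigl\|\sum_{i\in I}y_iq_i\Bigr\|\leq\|y\|_1.
\end{equation}

Fix $0<\ep\leq1/10$ and give $Z=K\times\R$ the norm $\|(y,t)\|=\ep^{-1}\|y\|_1+|t|$. A \emph{staircase} is determined by an integer $T\geq2$, a number $0<h\leq1$ and, for each $1\leq i\leq n=TN$, a translate $\varLambda_i$ of $h_i\mathbb{Z}$, where $h_i=\ep^{2i}h$. It is the map $\Phi:K\to Z$ given by
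\[\Phi(y)=(y,H(y)),\qquad H(y)=\sum_{i=1}^ns_i(y),\qquad s_i(y)=\max\{u\in\varLambda_i:u\leq y_i\}.\]
Since $-h_i<s_i(y)-y_i\leq0$ and $\sum_{i\leq n}y_i=0$, we have $|H|\leq1$.

\begin{lemma}\label{Extension}
For every staircase there is $F:Z\to E$ with $L(F)\leq1+15\ep$ and
\[F(\Phi(y))=\sum_{i=1}^ns_i(y)q_i\qquad(y\in K).\]
\end{lemma}
\begin{proof}
We first show that
\begin{equation}\label{Gap}
s_i(y)\neq s_i(y')\quad\Longrightarrow\quad\|\Phi(y)-\Phi(y')\|\geq(1-\ep)h_i.
\end{equation}
Let $l\leq i$ be the first index with $s_l(y)\neq s_l(y')$. For $p>l$, the number $s_p(y)-s_p(y')$ differs from $y_p-y'_p$ by at most $h_p$. By \eqref{Partial},
\[|H(y)-H(y')|\geq h_l-\|y-y'\|_1-\sum_{p>l}h_p\geq(1-\ep)h_l-\|y-y'\|_1,\]
which gives \eqref{Gap}.

Let $\varrho(z)$ be the distance from $z$ to $\Phi(K)$, and put $r_i=\ep^{2i+1}h$ for $i\geq0$. For $1\leq i\leq n$ consider the sets
\[A_i=\{\varrho<2r_i\},\qquad B_i=\{\varrho\geq r_{i-1}\}.\]
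Their distance is at least $(\ep^{-1}-2\ep)h_i\geq h_i$. Given $z\in A_i$, choose $y$ with $\|z-\Phi(y)\|<2\ep h_i$ and put $\sigma_i(z)=s_i(y)$. By \eqref{Gap}, this does not depend on the choice of $y$, and points with different values of $\sigma_i$ are at distance at least $(1-5\ep)h_i$. In particular $\sigma_i$ is locally constant on the open set $A_i$. For $z=(x,t)$ define
\[f_i(z)=\begin{cases}\sigma_i(z)-x_i&\text{if }z\in A_i,\\ 0&\text{if }z\in B_i.\end{cases}\]
With $y$ as above we have $|x_i-y_i|\leq2\ep^2h_i\leq\ep h_i$. So all values of $f_i$ lie in $[-(1+\ep)h_i,\ep h_i]$.

Let $z,z'\in A_i\cup B_i$. If both lie in $B_i$, or both lie in $A_i$ and $\sigma_i(z)=\sigma_i(z')$, then $|f_i(z)-f_i(z')|\leq\ep\|z-z'\|$. In all other cases $\|z-z'\|\geq(1-5\ep)h_i$. Thus
\[L(f_i)\leq\frac{1+2\ep}{1-5\ep}\leq1+14\ep.\]
Extend $f_i$ to $Z$ by McShane's theorem and put $F=\sum_{i=1}^nf_iq_i$. Since $\sum_{i\leq n}y_iq_i=0$ on $K$, the map $F$ has the required values on $\Phi(K)$.

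To estimate $L(F)$, fix $z\in Z$. Let $i\in\{1,\ldots,n\}$ be the first index with $\varrho(z)>r_i$. If there is none, let $i=n+1$ and $f_{n+1}=0$. For $l<i$ we have $z\in A_l$, and for $l>i$ the point $z$ is interior to $B_l$. So, for $(x,t)$ in a neighborhood of $z$,
\[F(x,t)=\text{constant}-\sum_{l<i}x_lq_l+f_i(x,t)q_i.\]
By \eqref{Partial}, the middle term is $\ep$-Lipschitz. Hence $F$ is locally $(1+15\ep)$-Lipschitz. Subdividing segments gives the same bound globally.
\end{proof}

\begin{lemma}\label{Jumps}
Let $|\cdot|$ be any norm on $Z$ with $|(0,1)|=1$. There are a staircase, a finite set $S\subset Z$ and an operator $U:E\to\F(S,|\cdot|)$ such that $\|U\|\leq1+\ep$ and $\widehat FU=\Id_E$, where $F$ is the map from Lemma \ref{Extension}.
\end{lemma}
\begin{proof}
In this proof $\F(Z)$ refers to the norm $|\cdot|$. On $K$ we use the Euclidean structure of $\R^N$, and $d\mathcal{H}$ denotes surface measure on hyperplanes of $K$ (counting measure if $\dim K=1$). Let $a_i>0$ be the Euclidean norm of the functional $y\mapsto y_i$ on $K$. Fix a smooth, compactly supported probability density $\omega$ on $K$.

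The integer $T\geq2$ will be specified at the end. Put $\varPi_i=\{y\in K:y_i\in\varLambda_i\}$ and
\[c_i=\frac{h_i}{a_i}\int_{\varPi_i}\omega\,d\mathcal{H}.\]
This is a Riemann sum, of mesh $h_i$, for the density of $y_i$ under $\omega$. That density is continuous and compactly supported. So, given $T$, we can fix $h$ so small that $|c_i-1|\leq1/T$ for all $i\leq n$ and all translates $\varLambda_i$. We then choose the translates one after another so that the hyperplanes $\{y_i=u\}$, for $i\leq n$ and $u\in\varLambda_i$, are pairwise distinct. At each stage only countably many translates are excluded.

These hyperplanes form a locally finite family. They cut $K$ into open convex cells, and on each cell all the functions $s_i$ are constant. Almost every $y\in\varPi_i$ lies on just one hyperplane. When it is crossed at $y$ in the direction of increasing $y_i$, the function $s_i$ increases by $h_i$ and the other $s_l$ do not change. Since $F$ is continuous, the one-sided limits $\Phi^\pm(y)$ of $\Phi$ satisfy
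\[\Phi^+(y)-\Phi^-(y)=(0,h_i),\qquad F(\Phi^+(y))-F(\Phi^-(y))=h_iq_i.\]
Consider the Bochner integrals
\[\mu_i=\frac1{a_i}\int_{\varPi_i}\bigl(\delta_{\Phi^+(y)}-\delta_{\Phi^-(y)}\bigr)\,\omega(y)\,d\mathcal{H}(y)\in\F(Z).\]
They satisfy $\|\mu_i\|\leq c_i$ and $\widehat F\mu_i=c_iq_i$.

We claim that there is a constant $C$, depending only on $K$, $\omega$ and $|\cdot|$, such that
\begin{equation}\label{Relation}
\Bigl\|\sum_{i=1}^nv_i\mu_i\Bigr\|\leq C\|v\|_1\qquad(v\in K).
\end{equation}
Let $f\in\Lip(Z)$ have norm at most $1$, and put $g=f\circ\Phi$. Then $|g(y)|\leq|(y,0)|+1$. On each cell $H$ is constant, so $g$ is Lipschitz there and $|\partial_vg|\leq|(v,0)|$ almost everywhere. Apply the divergence theorem to the field $\omega gv$ on each of the finitely many cells which meet the support of $\omega$, and add the results. The unit normal to $\varPi_i$ in the direction of increasing $y_i$ has inner product $v_i/a_i$ with $v$. We obtain
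\[\sum_{i=1}^nv_i\langle f,\mu_i\rangle=-\sum_{\text{cells }O}\int_O(\omega\,\partial_vg+g\,\partial_v\omega)\,dy.\]
The right side has modulus at most $|(v,0)|+\int_K(|(y,0)|+1)|\partial_v\omega|\,dy$. This bound does not involve the staircase, and \eqref{Relation} follows.

Now define $W:\ell_1^N\to\F(Z)$ by
\[Wv=\frac1T\sum_{i=1}^nv_i\frac{\mu_i}{c_i}.\]
Each coordinate of $v$ occurs $T$ times in the sum, so $\|W\|\leq1$ and $\widehat FW=Q$. Also $\|\mu_i/c_i-\mu_i\|\leq|1-c_i|\leq1/T$. Together with \eqref{Relation} this gives
\[\|Wv\|\leq\frac{C+1}T\|v\|_1\qquad(v\in K).\]

For $j\leq m$ put $w_j=(e_j-e_{j+m})/2$, so that $Qw_j=q_j$. Fix, independently of $T$, a linear map $R:E\to\Span\{w_1,\ldots,w_m\}$ with $QR=\Id_E$. Then $\widehat FWR=\Id_E$. Moreover $Rq_j-w_j\in K$, whence
\[\|WR\|=\max_{j\leq m}\|WRq_j\|\leq1+\frac{C+1}T\max_{j\leq m}\|Rq_j-w_j\|_1.\]
Choose $T$ so large that $\|WR\|<1+\ep$. Finitely supported elements are dense in $\F(Z)$, so $WR$ is a norm limit of operators $U'$, each with range in $\F(S)$ for some finite set $S$. If $U'$ is close enough to $WR$, then $U=U'(\widehat FU')^{-1}$ is as required.
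\end{proof}

\begin{lemma}\label{Transfer}
For every finite-dimensional Banach space $E$ and every $\eta>0$ there is a finite set $S\subset\ell_2$ with the following property. If $u$ embeds $S$ into a metric space $M$ with distortion at most $D$, then there are an operator $U_0:E\to\F(u(S))$ and a Lipschitz map $F_0:M\to E$ with
\[\widehat F_0U_0=\Id_E\quad\text{and}\quad\|U_0\|L(F_0)\leq(1+\eta)D.\]
\end{lemma}
\begin{proof}
After an arbitrarily small change of norm, the unit ball of $E$ is a polytope. So we may use the notation above. Put $\lambda=N/\ep^2$ and apply Lemma \ref{Jumps} to the Euclidean norm
\[|(y,t)|=\left(\lambda^2\|y\|_2^2+t^2\right)^{1/2}.\]
We obtain $S$, $U$ and $F$, and we regard $(S,|\cdot|)$ as a subset of $\ell_2$.

Rescaling the metric of $M$, we may assume that $L(u^{-1})\leq1$ and $L(u)\leq D$. The last coordinate of $u^{-1}$ is $1$-Lipschitz. Its coordinates in a $\|\cdot\|_2$-orthonormal basis of $K$ are $\lambda^{-1}$-Lipschitz. Extending all of them by McShane's theorem, we get an extension $\pi:M\to Z$ of $u^{-1}$. The $K$-component of $\pi$ has Lipschitz number at most $N/\lambda=\ep^2$ with respect to $\|\cdot\|_1$. Hence $\pi$ is $(1+\ep)$-Lipschitz into $(Z,\|\cdot\|)$.

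Put $U_0=u_*U$ and $F_0=F\circ\pi$. Then $\widehat F_0U_0=\widehat FU=\Id_E$ and $\|U_0\|L(F_0)\leq(1+\ep)^2(1+15\ep)D$. It suffices to take $\ep$ small.
\end{proof}

\begin{theorem}\label{RichSum}
Let $M$ be $(\kappa,D)$-rich and let $(E_\alpha)_{\alpha<\kappa}$ be finite-dimensional Banach spaces. Then $\left(\bigoplus_{\alpha<\kappa}E_\alpha\right)_{\ell_1}\compl\F(M)$ with any constant greater than $D$.
\end{theorem}
\begin{proof}
Given $\eta>0$, let $S_\alpha$ be the set which Lemma \ref{Transfer} assigns to $E_\alpha$. Embed these sets into balls of $M$ satisfying \eqref{Separated} with $\theta=2e^{1/\eta}$. Proposition \ref{Gluing} then gives the constant $(1+\eta)^2D$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MainSum}]
The first assertion follows from Proposition \ref{Rich} and Theorem \ref{RichSum}. Put $Y=\left(\bigoplus_{\alpha<\kappa}E_\alpha\right)_{\ell_1}$. Its countable $\ell_1$-sum $\ell_1(Y)$ is again an $\ell_1$-sum of $\kappa$ finite-dimensional spaces. So, for some Banach space $Y'$,
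\[\F(X)\sim Y'\oplus\ell_1(Y)\sim Y'\oplus\ell_1(Y)\oplus Y\sim\F(X)\oplus Y.\]
Applying \eqref{CG} to the last occurrence of $\F(X)$ gives the second assertion.
\end{proof}

\section{On the classification of Lipschitz function spaces}
\label{Sec-ellinfty}

Fix a sequence $(Y_n)_n$ of finite-dimensional spaces such that every finite-dimensional Banach space is $2$-isomorphic to one of its terms. Put
\[C_\infty(\kappa)=\left(\bigoplus_{(\alpha,n)\in\kappa\times\N}Y_n\right)_{\ell_\infty}.\]
This space is isometric to its countable $\ell_\infty$-sum. It contains a complemented copy of every $\ell_\infty$-sum of at most $\kappa$ finite-dimensional spaces. Hence, by \eqref{Ultra},
\begin{equation}\label{Upper}
\Lip(M)\compl C_\infty(\kappa)\quad\text{whenever $M$ has density at most $\kappa$.}
\end{equation}

\begin{theorem}\label{Model}
Let $M_0$ be an infinite-dimensional convex subset of a Banach space, or a net in an infinite-dimensional Banach space. Let $M$ be a metric space containing a bi-Lipschitz copy of $M_0$. If $M_0$ and $M$ both have density $\kappa$, then
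\[\Lip(M)\sim C_\infty(\kappa).\]
\end{theorem}
\begin{proof}
By Proposition \ref{Rich}, $M$ is $(\kappa,D)$-rich for some $D$. Theorem \ref{RichSum} gives $\bigl(\bigoplus_{(\alpha,n)\in\kappa\times\N}Y_n^*\bigr)_{\ell_1}\compl\F(M)$, and so $C_\infty(\kappa)\compl\Lip(M)$. In view of \eqref{Upper}, Pe{\l}czy\'nski's decomposition method finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Classification}]
By Theorem \ref{Model}, it only remains to see that $C_\infty(\kappa)\not\sim C_\infty(\kappa')$ when $\kappa<\kappa'$. The points of $C_\infty(\kappa)$ are separated by $\kappa$ functionals. This is false for $c_0(\kappa')$, since each functional on it has countable support. As $c_0(\kappa')$ embeds into $C_\infty(\kappa')$, the two spaces are not isomorphic.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Nets}]
The finite-dimensional case is in \cite[\S 1]{CCD}. If $X$ is infinite-dimensional, then $\mathcal{N}$ has the same density as $X$, because $\bigcup_nn^{-1}\mathcal{N}$ is dense in $X$. Theorem \ref{Model} applies to both spaces.
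\end{proof}

\begin{proof}[Proof of Corollary \ref{Universal}]
Lindenstrauss \cite{Lind} proved that $Y^*$ is complemented in $\Lip(Y)$ for every Banach space $Y$. By \eqref{Upper} and Theorem \ref{Model},
\[Y^*\compl\Lip(Y)\compl C_\infty(\kappa)\sim\Lip(X).\]
Now let $Y$ be a separable space without the approximation property \cite{Enflo}. Then $Y^*$ also fails this property, which passes to complemented subspaces.
\end{proof}

\begin{remark}
The set $S$ in Lemma \ref{Transfer} spans at most $N$ dimensions. Thus $\ell_\infty^n$ embeds almost isometrically into the free space over the Euclidean space of dimension $2^n$. Since the dimension grows with $E$, our method does not decide whether $\Lip(\R^d)\sim\Lip(\ell_2)$ for some finite $d\geq2$. Nor does it decide the question, going back to \cite{Bour}, of whether $\F(\R^2)$ has finite cotype.
\end{remark}

\section{On squares of Lipschitz-free spaces}
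\label{Sec-Square}

As in Figiel's example \cite{Figiel}, our space is a sum of finite-dimensional spaces of rapidly growing dimension. Here they are free spaces over random graphs. That a random metric space might work was suggested in \cite[\S 2]{Aliaga}. The use of sparsity to show that small parts of a random graph behave like trees is familiar from \cite{ALNRRV}.

\begin{lemma}\label{Factor}
For all integers $g\geq2$ and $n\geq1$ there are arbitrarily large connected graphs $G$ which satisfy Proposition \ref{RandomGraph}{\upshape(i)} and have the following property. Every operator $B:\F(G)\to Y$ with $\dim Y\leq n$ and $\|B\|\leq1$ factors as $B=B_2B_1$ through a finite-dimensional $\ell_1$-space, with $\|B_1\|\leq110$ and $\|B_2\|\leq1$.
\end{lemma}
\begin{proof}
Take $G=(V,\Ed)$ from Proposition \ref{RandomGraph} with $\tau=(8g+1)^{-n}$. By (ii), every ball of radius $2g$ contains more than half of the vertices. So $G$ is connected, with diameter at most $4g$. The vectors $B\delta_x$ lie in a ball of radius $4g$ in $Y$, which can be covered by $(8g+1)^n$ balls of radius $1$. Hence there are $A\subset V$ and $y_0\in Y$ with $|A|\geq\tau N$ and $\|B\delta_a-y_0\|\leq1$ for all $a\in A$.

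Put $\varrho(x)=d(x,A)$ and $V_r=\{\varrho\geq r\}$. For $r\geq1$ we have $V_{r+1}^+\subset V_r\subset V\setminus A$, so (ii) gives $b|V_{r+1}|\leq|V_r|$. Therefore $|V_{6q}|\leq N/b^{5q}$ for every integer $q\geq1$, and (iii) applies to all subsets of $V_{6q}$.

We will construct a $108$-Lipschitz map $\varphi:V\to\ell_1(\Ed)$ such that each $\varphi(x)$ is a convex combination of walks from $A$ to $x$. Let $\gamma(x)$ be a shortest walk from $A$ to $x$.

Fix $q$. Take $q$ copies of each edge spanned by $V_{6q}$ and $q+1$ copies of each vertex of $V_{6q}$. By (iii) and Hall's theorem, we can assign to the copies of the edges distinct copies of their endpoints. This gives a bipartite multigraph between edges and vertices, with degrees equal to $q$ on the first side and at most $q+1$ on the second. By K\H{o}nig's edge coloring theorem it splits into $q+1$ matchings. Each matching defines a map $\pi:V_{6q}\to V_{6q}$: we put $\pi x=y$ if $x$ is matched with the edge $xy$, and $\pi x=x$ if $x$ is unmatched. For every edge $xy$ in $V_{6q}$, all but one of these $q+1$ maps satisfy $\pi x=y$ or $\pi y=x$.

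For each such $\pi$ and $x\in V_{6q}$, define
\[\psi_{\pi,0}(x)=\gamma(x),\qquad\psi_{\pi,l+1}(x)=\psi_{\pi,l}(\pi x)+[\pi x,x].\]
Then $\psi_{\pi,l}(x)$ is a walk from $A$ to $x$ of length at most $\varrho(x)+2l$. Put $\psi_\pi=q^{-1}\sum_{l=0}^{q-1}\psi_{\pi,l}$, and let $\varphi_q$ be the average of the $q+1$ maps $\psi_\pi$. Let $xy$ be an edge with $6q\leq\varrho(x),\varrho(y)\leq24q$. If $\pi x=y$, then
\[\psi_\pi(x)-\psi_\pi(y)=[y,x]+q^{-1}\bigl(\psi_{\pi,0}(x)-\psi_{\pi,q}(x)\bigr)\]
has norm at most $51$. The case $\pi y=x$ is symmetric. For the exceptional map the norm is at most $52q$. Consequently $\|\varphi_q(x)-\varphi_q(y)\|_1\leq103$.

Now put $\varphi(x)=\gamma(x)$ if $\varrho(x)<12$. If $12q\leq\varrho(x)\leq24q$ with $q\in\{1,2,4,\ldots\}$, put
\[\varphi(x)=(1-t)\varphi_q(x)+t\varphi_{2q}(x),\qquad t=\frac{\varrho(x)}{12q}-1.\]
The definitions agree where two ranges meet. If both ends of an edge $xy$ lie in one range, then
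\[\|\varphi(x)-\varphi(y)\|_1\leq103+\frac{26q+28q}{12q}\leq108.\]
Otherwise $\varrho(x),\varrho(y)\leq12$, and both vectors have norm at most $14$. So $L(\varphi)\leq108$.

Finally, $\partial\varphi(x)=\delta_x-\sum_{a\in A}w_x(a)\delta_a$ for some probability vector $w_x$ on $A$. The map $\Psi(x)=(\varphi(x),w_x)$ into $\ell_1(\Ed)\oplus_1\ell_1(A)$ is $110$-Lipschitz. The operator
\[B_2(\xi,w)=B\partial\xi+\sum_{a\in A}w(a)(B\delta_a-y_0)\]
has norm at most $1$, and $B_2\Psi(x)=B\delta_x-y_0$. We take $B_1=\widehat\Psi$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Square}]
Choose graphs $G_j=(V_j,\Ed_j)$, $j\geq1$, inductively from Lemma \ref{Factor}, with
\[g=j+1,\qquad n=1+2\sum_{i<j}|V_i|,\qquad|V_j|\geq4\sum_{i<j}|\Ed_i|.\]
Rescale $G_j$ to have diameter $1/j$ and glue all these spaces at their base points, measuring distances between different pieces through the common point. The result is a countable compact space $M$. Rescaling does not change a free space isometrically, so $\F(M)$ is isometric to $\bigl(\bigoplus_j\F(G_j)\bigr)_{\ell_1}$, see \cite[Proposition 4.2]{Aliaga}.

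Suppose that $\Lip(M)\oplus\Lip(M)\compl\Lip(M)$. Fix $j$ and put $Y=\F(G_j)\oplus_1\F(G_j)$. Then $Y^*\compl\F(M)^*$ with a constant independent of $j$. Taking adjoints and using the principle of local reflexivity, we find $U:Y\to\F(M)$ and $B:\F(M)\to Y$ with
\[BU=\Id_Y,\qquad\|B\|\leq1,\qquad\|U\|\leq\lambda,\]
where $\lambda$ does not depend on $j$. Split $\F(M)$ into $X_0=\bigl(\bigoplus_{i\leq j}\F(G_i)\bigr)_{\ell_1}$ and the sum of the remaining terms. Accordingly, write $\Id_Y=B_0U_0+B'U'$. Consider the quotient maps
\[\partial_Y:W=\ell_1(\Ed_j)\oplus_1\ell_1(\Ed_j)\to Y,\qquad\partial_0:W_0=\Bigl(\bigoplus_{i\leq j}\ell_1(\Ed_i)\Bigr)_{\ell_1}\to X_0.\]

Operators defined on $\ell_1$-spaces lift through these maps with the same norm. So there are $\widetilde U:W\to W_0$ and $\widetilde B:W_0\to W$ with
\[\partial_0\widetilde U=U_0\partial_Y,\qquad\partial_Y\widetilde B=B_0\partial_0,\qquad\|\widetilde U\|\leq\lambda,\qquad\|\widetilde B\|\leq1.\]
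By Lemma \ref{Factor}, for each $i>j$ the restriction of $B'$ to $\F(G_i)$ lifts through $\partial_Y$ with norm at most $110$. Hence so does $B'$, and $B'U'=\partial_YR$ for some $R:Y\to W$ with $\|R\|\leq110\lambda$. Put
\[J=\Id_W-\widetilde B\widetilde U-R\partial_Y.\]
Then $\partial_YJ=0$ and $\|J\|\leq1+111\lambda$. Let $P$ be the coordinate projection of $W$ which deletes, in both copies of $G_j$, the edges lying on cycles of length less than $j+1$. It deletes at most $|V_j|/4$ coordinates. We estimate the Hilbert--Schmidt norm of the matrix $PJ$ in two ways.

The $2|\Ed_j|$ columns of $J$ lie in $\ker\partial_Y$ and have $\ell_1$-norm at most $\|J\|$. By \eqref{Girth}, each column $z$ satisfies $\|Pz\|_2^2\leq\|Pz\|_\infty\|z\|_1\leq\|J\|^2/(j+1)$. Thus
\[\|PJ\|_{HS}^2\leq\frac{2|\Ed_j|\,\|J\|^2}{j+1}.\]

On the other hand, $PJ$ fixes every $z\in\ker\partial_Y$ with $\widetilde Uz=0$ and $Pz=z$. Put $\beta_i=|\Ed_i|-|V_i|+1$, and note that $\beta_j\geq|\Ed_j|/2\geq|V_j|$. The space $\ker\partial_Y$ has dimension $2\beta_j$. The operator $\widetilde U$ maps it into $\ker\partial_0$, which has dimension $\sum_{i\leq j}\beta_i$. So $PJ$ is the identity on a subspace of dimension at least
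\[2\beta_j-\sum_{i\leq j}\beta_i-\frac{|V_j|}4\geq\beta_j-\frac{|V_j|}2\geq\frac{|\Ed_j|}4.\]
It follows that $\|PJ\|_{HS}^2\geq|\Ed_j|/4$. The two estimates give $j+1\leq8(1+111\lambda)^2$ for every $j$, which is absurd.

If $\F(M)$ were isomorphic to its countable $\ell_1$-sum, it would be isomorphic to its square. The same would then hold for $\Lip(M)$, and we have just excluded this.
\end{proof}

\end{document}
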